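\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\Th}{\widehat T}

\begin{document}

\title[Longest subsequences in a pattern class]
{On the Fluctuations of the Longest Subsequence of a Random Permutation in a Pattern Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $l_N$ be the length of the longest subsequence of a random permutation of $N$ numbers whose pattern lies in a given class closed under direct sums. Under a gap condition, which holds for every finitely generated class, we prove that $l_N$ has variance $N^{1/3+o(1)}$, that its mean falls below the leading term by $N^{1/6+o(1)}$, and that optimal subsequences deviate from the diagonal by $N^{5/6+o(1)}$. Thus the exponents found by Baik, Deift and Johansson for increasing subsequences are universal in this family. The proof needs no exact formula, no stationary measure and no planar ordering of optimal paths. It is based on cutting the random environment along a competition interface and sliding one side relative to the other.
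\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\pi$ be uniformly distributed on $S_N$. The \emph{pattern} of a subsequence $\pi(i_1),\dots,\pi(i_k)$ is the element of $S_k$ with the same relative order. A \emph{class} $\cC$ is a set of permutations which contains all patterns of its members. We always assume that $1\in\cC$ and that some permutation is not in $\cC$. Let $l_N=l_N(\cC)$ be the length of the longest subsequence of $\pi$ with pattern in $\cC$.

The direct sum $\alpha\oplus\beta$ is formed by placing the graph of $\beta$ above and to the right of the graph of $\alpha$. Every permutation is uniquely a direct sum of indecomposable ones, its \emph{blocks}. We consider classes which are \emph{sum-closed}, that is, closed under $\oplus$. If the only block allowed is $1$, then $l_N$ is the length of the longest increasing subsequence. If the blocks $1$ and $21$ are allowed and $\pi=4\ 2\ 1\ 5\ 6\ 3$, then $2\ 1\ 5\ 6$ is optimal and $l_6=4$.

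For increasing subsequences, Baik, Deift and Johansson \cite{BDJ} proved that $(l_N-2\sqrt N)/N^{1/6}$ converges, with all moments, to the Tracy--Widom law. Johansson \cite{Jo} then found the transversal exponent. The problem for general classes was studied by Albert \cite{Al}; see also \cite{St}. For a sum-closed class the limit
\[
\mu=\lim_{N\to\infty}\E\, l_N(\cC)/\sqrt N
\]
exists by Hammersley's argument \cite{Ha} and is finite by the Marcus--Tardos theorem \cite{MT}. General concentration inequalities bound the fluctuations by $N^{1/4}$.

The scale $N^{1/6}$ is expected to have nothing to do with exact solvability. It is the scale $t^{1/3}$, $t=\sqrt N$, of the Kardar--Parisi--Zhang universality class. Its published proofs, however, rest on exact formulas or on explicit stationary measures, as in \cite{CG,BCS}. In their absence the known bounds are far apart. For first-passage percolation see the lower bounds of \cite{NP}, the variance bound $t/\log t$ of \cite{BKS}, and its recent improvements for rotationally invariant models \cite{BSS2,AB}.

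\bigskip
To state our results, let $\cI$ be the class of all patterns contained in indecomposable members of $\cC$. We assume that a single block cannot compete with a sum of many:
\begin{equation}\label{gap}
\limsup_{N\to\infty}\E\, l_N(\cI)/\sqrt N<\mu .
\end{equation}
If $\cC$ has finitely many indecomposable members, the left side is zero and \eqref{gap} holds. It also holds for the sum closure of $\mathcal D\cup S_1\cup\dots\cup S_k$, where $\mathcal D$ is any class and $k$ is large, because then $\mu\to\infty$ with $k$ while the left side stays bounded.

\begin{thm}\label{thm1}
Let $\cC$ be a sum-closed class satisfying \eqref{gap}. Then, as $N\to\infty$,
\[
\mu\sqrt N-\E\, l_N=N^{1/6+o(1)},\qquad
\E|l_N-\E\, l_N|^p=N^{p/6+o(1)}\quad\text{for every }p\ge1 .
\]
In particular $\operatorname{Var}(l_N)=N^{1/3+o(1)}$.
\end{thm}

\begin{thm}\label{thm2}
Under the same assumptions, let $\epsilon>0$. With probability tending to one, every longest subsequence $\pi(i_1),\dots,\pi(i_k)$ with pattern in $\cC$ satisfies
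\[
N^{5/6-\epsilon}\le\max_j|\pi(i_j)-i_j|\le N^{5/6+\epsilon}.
\]
\end{thm}

We expect the limit law to be that of Tracy and Widom, but we do not prove this. Nor do we treat classes for which \eqref{gap} fails.

\bigskip
After Poissonization the problem becomes one of last passage percolation. This model is not planar: two crossing paths cannot always be uncrossed without loss. With the blocks $1$ and $21$, three points in the pattern $231$ already give a counterexample. Optimal paths from different sources may therefore braid, and the usual monotone couplings are unavailable.

Our method is as follows. Take two sources at distance $x$, let $\delta_x$ be the difference of their passage times to a target, and give the second source a handicap $\theta$. Reveal the environment in order of time, cut it along the boundary between the territories of the two sources, and slide one side by $m$. The result is again a Poisson process, and the sources are now at distance $x+m$. The winning path survives unless $\delta_x$ is close to $\theta$. For $m=-1$ this bounds the $x$-derivative of $\E(\delta_x-\theta)_+$ by its second $\theta$-derivative. Hence $\delta_x$ is at most diffusive in $x$, and the upper bounds follow.

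For the lower bounds we take $m>0$ and fill the resulting corridor with fresh points. Braiding causes a loss of some size $\sigma$, but only for $\theta$ in a window of essentially bounded length. On the other hand, the fresh points can improve the \emph{losing} path by about $\sigma$, which yields a gain for $\theta$ in a window of length about $\sigma$. For a suitable mesoscopic $m$ the gain $\sigma^2$ beats the loss $\sigma$, so $\delta_x$ is at least diffusive.

Several ingredients come from earlier work. Competition interfaces were studied in \cite{HP,FP}. The passage from concentration to the mean in Lemma~\ref{line} is in the spirit of \cite{Ax}, and the change of intensity in Section~\ref{s-scale} is in that of \cite{NP}. Record scales are used in \cite{BSS1}. The counting of local modifications in Section~\ref{s-lower} is related to \cite{AG}.

\bigskip
Section~\ref{s-model} sets up the Poisson model. The cutting construction and the upper bound are in Section~\ref{s-cut}. In Section~\ref{s-scale} we find a scale on which paths can be improved, and in Section~\ref{s-lower} we use it to prove the lower bound. Section~\ref{s-dep} returns to permutations, and Section~\ref{s-pf} completes the proofs.

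\bigskip
\textbf{Notational remarks.} Throughout, $n$ is a large parameter, and $C,c$ are positive constants which may depend on $\cC$ and change from line to line. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability, uniformly in the other parameters. We write $X=O^*(Y)$ for $|X|\le(\log n)^CY$. Statements about all points or all rectangles refer to those in $[-10n,10n]^2$. All passage times are bounded by the number of points in this square, so negligible events make negligible contributions to expectations.

\section{{\bf The Poisson Model}}\label{s-model}

Let $\omega$ be a Poisson process of rate one in the plane. A point $(u_1,u_2)$ has \emph{time} $s=(u_1+u_2)/2$ and \emph{position} $y=(u_1-u_2)/2$. From now on points are written as $(s,y)$, and ``left'' and ``right'' refer to $y$. The coordinatewise order becomes: $u\le v$ if $|y_v-y_u|\le s_v-s_u$. The open rectangle with corners $u\le v$ has area $d(u,v)^2$, where
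\[
d(u,v)=\sqrt{(s_v-s_u)^2-(y_v-y_u)^2}.
\]
The \emph{duration} of the pair $u,v$ is $s_v-s_u$, and its \emph{slope} is $(y_v-y_u)/(s_v-s_u)$. Bounds on slopes refer to absolute values.

A \emph{chain} from $u$ to $v$ is a subset of $\omega$ in this rectangle whose pattern lies in $\cC$. Let $T(u,v)$ be the largest size of a chain, with $T=-\infty$ unless $u\le v$. Chains of this size are called \emph{optimal}. Put
\[
Z(u,v)=T(u,v)-\mu\, d(u,v).
\]
Since $\cC$ is sum-closed, $T(u,v)\ge T(u,z)+T(z,v)$. Area-preserving rescalings of the two original axes preserve patterns. So the law of $T(u,v)$ depends only on $t=d(u,v)$, and we write $T_t$ for a variable with this law. Superadditivity, Lemma~\ref{dep} (whose proof is independent of the rest of the paper), and random thinning of an optimal chain give
\begin{equation}\label{mean}
\E T_t\le\mu t,\qquad \E T_t/t\to\mu,\qquad 0\le \E T_t-\E T_{t'}\le2\mu(t-t')\quad(t'\le t).
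\end{equation}
Subsets of chains are chains. The inequality of \cite{BLM} for the largest subset with a hereditary property therefore gives, by Poisson approximation,
\begin{equation}\label{conc}
\Prob(|T_t-\E T_t|\ge r)\le2\exp\bigl(-r^2/(2\E T_t+2r)\bigr).
\end{equation}
The same inequality holds for the class $\cI$, and for the point-to-line time
\[
H_t(y)=\max_{y'}T\bigl((0,y),(t,y')\bigr).
\]
Every rectangle lies between two rectangles, with values of $d$ within one of its own, from a fixed family of size $n^C$. So estimates for a single rectangle which hold w.o.p.\ hold for all rectangles at once.

Given a chain, enclose each block in an open rectangle slightly larger than its bounding box. The polygon from $u$ to $v$ through the lowest and highest corners of these rectangles is the \emph{curve} of the chain. It is the graph of a $1$-Lipschitz function $y=\gamma(s)$, and we write $\gamma[s]=(s,\gamma(s))$. Points of the curve outside the small rectangles are \emph{joints}. A chain splits exactly at a joint. It splits at any other point of its curve after one block is discarded.

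\begin{lem}\label{blocks}
Let $b$ be the largest size of a block of any optimal chain. Then $\Prob(b\ge j)\le n^Ce^{-cj}$. In particular $b=O^*(1)$ w.o.p.
\end{lem}

\begin{proof}
A block of an optimal chain is itself optimal in its small rectangle, and its pattern lies in $\cI$. So if $b\ge j$, there is a rectangle in which the passage times for $\cC$ and $\cI$ are equal and at least $j$. For a rectangle with $d\le j/(4\mu)$ this has probability at most $Ce^{-cj}$, by \eqref{conc}. For larger $d$, condition \eqref{gap} forces one of the two passage times to differ from its mean by $cd$, which has probability at most $Ce^{-cd}$. Sum over the fixed family.
\end{proof}

A \emph{gauge} is a nondecreasing function $\sigma\ge c$, possibly depending on $n$, such that $\sigma(t)/t$ is nonincreasing and w.o.p.\ $Z(u,v)=O^*(\sigma(d(u,v)))$ for all $u\le v$. Given a gauge, put $w(t)=\sqrt{t\sigma(t)}$.

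\begin{lem}\label{reg}
Let $\sigma$ be a gauge. W.o.p.\ the following hold.
\begin{enumerate}
\item[(i)] If $\gamma$ is the curve of an optimal chain whose endpoints have slope $V$, then $\gamma(s')-\gamma(s)=V(s'-s)+O^*(w(s'-s))$ for all $s<s'$.
\item[(ii)] Let $h/\sigma(h)$ exceed a suitable power of $\log n$. Suppose that $u,v$ have duration at least $10h$ and slope $O^*(w(h)/h)$. If $u$ and $v$ are moved by at most $h$ in time and by $O^*(w(h))$ in position, then $T(u,v)-\mu(s_v-s_u)$ and $Z(u,v)$ change by $O^*(\sigma(h))$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $z\le z'\le z''$ on the curve we have $T(z,z')+T(z',z'')\ge T(z,z'')-3b$. Let $z,z''$ have duration $\Delta$, let $z'$ be at the middle time, and let the slopes of the two halves differ from that of the whole by $\pm\alpha$. The second derivative of $\sqrt{1-V^2}$ is at most $-1$, so
\[
\Delta\alpha^2/2\le d(z,z'')-d(z,z')-d(z',z'')=O^*(\sigma(\Delta)).
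\]
Summing over $O(\log n)$ generations, the slope on a dyadic subinterval of length $\Delta\ge1$ is $V+O^*(w(\Delta)/\Delta)$. Any interval is a union of $O(\log n)$ such subintervals and two pieces of bounded length.

(ii) Let $u',v'$ be the new points. Take $p=\gamma[s_u+2h]$ and $q=\gamma[s_v-2h]$ on an optimal curve from $u$ to $v$. The pairs $(u,p)$, $(u',p)$, $(q,v)$, $(q,v')$ have duration between $h$ and $3h$ and displacement $O^*(w(h))$. For each of them, $T$ equals $\mu$ times the duration up to $O^*(\sigma(h))$. Rerouting through $p$ and $q$ gives one inequality, and exchanging the two pairs gives the other. Finally, at slope $V$ the function $s_v-s_u-d(u,v)$ has time derivatives $O(V^2)$ and position derivatives $O(V)$. So it too changes by $O^*(\sigma(h))$.
\end{proof}

\begin{lem}\label{line}
Let $0<\chi\le1/2$. Suppose that, for integers $1\le t\le n$, w.o.p.\ $H_t(0)-\E H_t(0)=O^*(t^\chi)$. Then $(1+t)^\chi$ is a gauge.
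\end{lem}

\begin{proof}
Put $f(t)=\E H_t(0)$. Restarting from a maximizer shows that $f$ is superadditive. By \eqref{mean} and \eqref{conc}, $f(t)/t\to\mu$. Hence $f(t)\le\mu t$. By thinning, $f(t+1)\le f(t)+C$, so the hypothesis extends to real $t\ge1$.

Cut an optimal chain for $H_{2t}(0)$ at time $t$. Its second half is bounded by a point-to-line time from one of $O(t)$ integer positions at time $t-1$. The hypothesis, with $n$ of order $t$, gives $f(2t)\le2f(t)+Ct^\chi\log^C(2t)$. Dividing by $2t$ and summing over $t,2t,4t,\dots$ gives $f(t)\ge\mu t-Ct^\chi\log^C(2t)$. So w.o.p.\ $H_t(0)=\mu t+O^*(t^\chi)$, which proves the upper bound on $Z$.

For the lower bound let $u=(0,0)$ and $v=(t,0)$, and let $z$ be a maximizer for $H_{t/2}(0)$. By the upper bound, w.o.p.
\[
t/2-O^*(t^\chi)\le d(u,z)=d(z,v)\le t/2 .
\]
Hence $Z(u,v)\ge Z(z,v)-O^*(t^\chi)$. Given $z$, the variable $T(z,v)$ has the law of $T_{d(z,v)}$. Repeat this step $O(\log n)$ times.
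\end{proof}

By \eqref{conc} and Lemma~\ref{line}, $(1+t)^{1/2}$ is a gauge. We can therefore fix a power $L$ of $\lceil\log n\rceil$ such that w.o.p.:
\begin{enumerate}
\item[(a)] if the endpoints of an optimal chain have slope at most $1/2$, then its curve has slope at most $3/4$ over every time interval of length at least $L$, and each of its blocks fits in a square of side $L$;
\item[(b)] no square of side $L$ contains more than $L^3$ points;
\item[(c)] for $L\le t\le n$, the maximizers for $H_t(y)$ have position within $t/8$ of $y$.
\end{enumerate}
For the second part of (a), note that the small rectangle of a block has $T\le b$, and hence $d=O^*(1)$. By the slope bound its duration is then $O^*(1)$.

Call a chain \emph{tame} if each block fits in a square of side $L$. Let $\Th(u,v)$ be the largest size of a tame chain. It is superadditive, and by (a) it equals $T(u,v)$ at slopes up to $1/2$. The curve of a tame chain has a joint in every time interval of length $2L$, and the points of the chain are within $2L$ of the curve in position. By (a) and (b), trimming an end of an optimal chain shows that, w.o.p.,
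\begin{equation}\label{lip}
\Th(u',v')\ge T(u,v)-O^*(1)
\end{equation}
whenever $u,v$ have slope at most $1/2$ and $u'\le v'$ are within $O^*(1)$ of $u,v$.

\section{{\bf Cutting Along the Interface and the Upper Bound}}\label{s-cut}

Fix an integer $t\le n$, a number $x$ with $L^2\le x\le t/8$, and a real $\theta$. Put $A=(0,0)$ and $B=(0,x)$. For $z\ge A$ define
\[
\rho(z)=\Th(B,z)-\Th(A,z)\in[-\infty,\infty).
\]
Call $z$ an \emph{$A$-point} if $z\ge A$ and $\rho(z)\le\theta$. Let $p$ be a joint of a largest tame chain from $A$ to $z$. Then
\[
\Th(A,z)=\Th(A,p)+\Th(p,z),\qquad \Th(B,z)\ge\Th(B,p)+\Th(p,z),
\]
so $\rho(p)\le\rho(z)$. Thus \emph{all joints on the way to an $A$-point are $A$-points}.

For integers $k\ge0$ define the \emph{wall}
\[
W_k=5L+\sup\{y:\ (s,y)\text{ is an $A$-point for some }s\in[k-3L,k]\}.
\]
It is finite, and it is determined by the points of $\omega$ at times before $k$. If $\gamma$ is the curve of a largest tame chain from $A$ to an $A$-point, then
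\begin{equation}\label{left}
W_k\ge\gamma(s)+2L\qquad\text{for }s\in[k,k+1]\text{ in the domain of }\gamma .
\end{equation}
It follows that $W_{k+1}\le W_k+CL$. The wall may, however, make large jumps to the left.

Let $m=-1$ or $m>0$. Define a new configuration $\omega'$ in each slab $k\le s<k+1$, $k\ge0$, as follows. Points with $y\le W_k$ are kept. If $m=-1$, points with $W_k<y\le W_k+1$ are deleted. All other points are moved by $m$ in position. If $m>0$, the \emph{corridor} $W_k<y\le W_k+m$ is filled from an independent Poisson process. At negative times put $\omega'=\omega$.

Given the earlier slabs, this is a fixed measure-preserving rearrangement of independent Poisson points. So \emph{$\omega'$ is a Poisson process of rate one}. Write $T'$ for its passage times, and put $B'=(0,x+m)$. For $z=(t,y)$ let $z^\sharp=z$ if $y\le W_t$, and $z^\sharp=(t,y+m)$ otherwise. Finally set
\[
M(z)=\max\{T(A,z),T(B,z)-\theta\},\qquad M'(z)=\max\{T'(A,z),T'(B',z)-\theta\}.
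\]

\begin{lem}\label{cut}
There is a fixed power $J$ of $\log n$ with the following property. Let $\sigma$ be a gauge and let $\tau$ be an integer with $200(|m|+L)\le\tau\le t$. W.o.p., for all $z=(t,y)$ with $|y|\le t/4$:
\begin{enumerate}
\item[(i)] if $\rho(z)\le\theta$, then $z^\sharp=z$ and $T'(A,z)\ge T(A,z)=M(z)$;
\item[(ii)] if $\rho(z)>\theta+J$, then $T'(B',z^\sharp)-\theta\ge T(B,z)-\theta=M(z)$;
\item[(iii)] otherwise $M'(z^\sharp)\ge M(z)-O^*\bigl(\sigma(\tau)+m^2/\tau+|my|/t\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
For these $z$ we have $\Th=T$ from both sources. Part (i) follows from \eqref{left}, since no point of an optimal chain from $A$ is moved.

(ii) Let $\gamma$ be the curve of an optimal chain from $B$ to $z$. We claim that no $A$-point $p$ with $s_p\le t$ has $y_p\ge\gamma(s_p)-20L$. Given the claim, $z$ and all points of the chain lie more than one unit to the right of the wall. They are then all moved by $m$, which proves (ii).

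Suppose such a $p$ exists. If $p$ is to the right of $\gamma$, then the curve of a largest tame chain from $A$ to $p$ meets $\gamma$, and we replace $p$ by a joint just before the meeting. So we may assume $|y_p-\gamma(s_p)|\le20L$. Since $p\ge A$, this forces $s_p\ge x/2-10L\ge100L$. By (a), $\gamma[s_p-100L]\le p$. If $s_p\le t-100L$, then also $p\le\gamma[s_p+100L]$, and
\[
T(A,z)\ge\Th(A,p)+\Th(p,z)\ge\Th(B,p)-\theta+\Th(p,z)\ge T(B,z)-\theta-O^*(1).
\]
If $s_p>t-100L$, the same conclusion follows from two applications of \eqref{lip}. For a suitable $J$ this contradicts $\rho(z)>\theta+J$.

(iii) Let $\Gamma$ be an optimal chain from $A$ to $z$, with curve $\gamma$. Then $|\Gamma|\ge M(z)-J$. This chain may cross the wall many times, and we first remove the repeated crossings.

Let $k$ be the last integer in $[0,t-\tau]$ with $W_k\ge\gamma(k)-5L$; the integer $0$ has this property. The points of $\Gamma$ at times between $k+1$ and $t-\tau$ are all moved by $m$. There is an $A$-point $p$ with $s_p\in[k-3L,k]$ and $y_p\ge\gamma(s_p)-14L$. Let $\Gamma_1$ be a largest tame chain from $A$ to $p$, with curve $\gamma_1$.

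If $y_p\le\gamma(s_p)$, put $\Gamma_0=\Gamma_1$ and $p_0=p$. Otherwise let $q$ be the last common point of $\gamma_1$ and $\gamma$, and put $p_0=\gamma[s_p]$. In this case let $\Gamma_0$ consist of the blocks of $\Gamma_1$ before $q$ and the blocks of $\Gamma$ between $q$ and $p_0$, and note that $\gamma\le\gamma_1$ after $q$.

In both cases \eqref{left} shows that no point of $\Gamma_0$ is moved. Moreover $|\Gamma_0|$ is at least the number of points of $\Gamma$ before time $s_p$, minus $O^*(1)$. In the first case this follows from (a) and (b). In the second it follows from (b) and the maximality of $\Gamma_1$.

If $k>t-3\tau$, join $p_0$ to $z^\sharp$ by an optimal chain in $\omega'$. Otherwise join $p_0$ to the translate of $\gamma[k+\tau]$, follow the translate of $\Gamma$ until time $t-\tau$, and then join to $z^\sharp$. Each joining piece replaces a piece of $\gamma$ with the same duration, which lies between $\tau$ and $4\tau$. The endpoints are displaced by at most $|m|+14L$. The replaced piece has slope at most $3/4$, and this slope equals $y/t+O^*(w(\tau)/\tau)$. So $d$ changes by $O^*(\sigma(\tau)+m^2/\tau+|my|/t)$. Since $\sigma$ is a gauge for both $\omega$ and $\omega'$, (iii) follows.
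\end{proof}

\begin{lem}\label{diff}
For integers $t\le n$ and $L^2\le X\le t/8$, w.o.p.\ $H_t(X)-H_t(0)=O^*(\sqrt X)$.
\end{lem}

\begin{proof}
Write $\delta_x=H_t(x)-H_t(0)$. Apply Lemma~\ref{cut} with $m=-1$, $\tau=400L$ and the gauge $(1+t)^{1/2}$, at a point $z$ which maximizes $M$ on the line $s=t$. This is allowed by (c). In case (iii) we have $0\le\delta_x-\theta\le J$. Now
\[
\E\max_zM(z)=\E H_t(0)+\E(\delta_x-\theta)_+ ,
\]
and the same holds for $M'$ with $x-1$ in place of $x$. So there is a power $J_1\ge J$ of $\log n$ such that, up to a negligible error,
\begin{equation}\label{heat}
\E(\delta_x-\theta)_+\le\E(\delta_{x-1}-\theta)_++J_1\Prob(0\le\delta_x-\theta\le J_1).
\end{equation}
By \eqref{lip} we may also assume that $|\delta_{L^2}|\le J_1$ w.o.p.

Put $\lambda=1/(4J_1\sqrt X)$, $\theta_0=\lambda^{-1}\log^2n$, and
\[
\phi(u)=1+\int_{-1/\lambda}^{\theta_0}\lambda^2e^{\lambda\theta}(u-\theta)_+\,d\theta .
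\]
Then $\phi(u)\ge\frac14\exp(\lambda\min(u,\theta_0))$. Integrating \eqref{heat} gives
\[
(1-4J_1^2\lambda^2)\,\E\phi(\delta_x)\le\E\phi(\delta_{x-1})+e^{\lambda\theta_0}\varepsilon_n ,
\]
with $\varepsilon_n$ negligible. Iterating from $L^2$ to $X$ gives $\E\phi(\delta_X)\le C+e^{\lambda\theta_0}\varepsilon_n'$, with $\varepsilon_n'$ negligible. Hence $\Prob(\delta_X\ge\theta_0)$ is negligible.

For the other tail, reflect $y\mapsto-y$. This replaces $\cC$ by the class of inverses of its members, which satisfies the same assumptions.
\end{proof}

The outcome of this section is the following.

\begin{lem}\label{upper}
For every $\epsilon>0$, the function $(1+t)^{\chi}$ is a gauge for some $\chi\in(1/3,1/3+\epsilon)$.
\end{lem}

\begin{proof}
Suppose that $(1+t)^\chi$ is a gauge, with $1/3<\chi\le1/2$. W.o.p.\ a maximizer $z$ for $H_t(0)$ has $d(A,z)\ge t-O^*(t^\chi)$. By Lemma~\ref{reg}(i), its optimal chains lie in a strip $|y|<X/2$, where $X\ge L^2$ is a deterministic integer with $X=O^*(t^{(1+\chi)/2})$. So $H_t(0)$ and $H_t(X)$ agree w.o.p.\ with two independent, identically distributed variables.

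If $X\le t/8$, Lemma~\ref{diff} shows that w.o.p.\ $H_t(0)$ is within $O^*(t^{(1+\chi)/4})$ of its median, and hence of its mean. If $X>t/8$, then $t=O^*(1)$ and the same bound is trivial. By Lemma~\ref{line} we may replace $\chi$ by $(1+\chi)/4$. Starting from $1/2$, the iterates decrease to $1/3$.
\end{proof}

\section{{\bf A Scale on Which Chains Can Be Improved}}\label{s-scale}

In this section we find a length at which the upper tail of $T_t$ has no sharp edge, measured on the scale of its own fluctuations. Let
\[
\|X\|_\psi=\inf\{r>0:\E e^{|X|/r}\le2\},\qquad S(t)=\|T_t-\mu t\|_\psi\quad(t\ge1).
\]
A maximum of $k\ge2$ variables has norm at most $C\log k$ times the largest norm. We also use the following consequence of \cite[Theorem 6.21]{LT}: for independent $X_i\ge0$,
\begin{equation}\label{HJ}
\Bigl\|\sum X_i\Bigr\|_\psi\le C\Bigl(\sum\E X_i+\|\max X_i\|_\psi\Bigr).
\end{equation}

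By \eqref{conc} and the gauge $(1+t)^{1/2}$, we have $S(t)\le Ct^{3/5}$. In the other direction,
\begin{equation}\label{crude}
\sup_{[t,2t]}S\ge ct^{1/9}\qquad\text{for large }t.
\end{equation}
To see this, put $\epsilon=t^{-8/9}$. Realize $T_t$ and $T_{(1+\epsilon)t}$ on the same square, with intensities $1$ and $(1+\epsilon)^2$. By Lemma~\ref{reg}(i), with probability tending to one each is determined by the points in a strip of area $t^{7/4}\log^Ct$. On this strip the two Poisson processes have total variation distance $o(1)$. So the two variables cannot be concentrated within $o(\epsilon t)$ of $\mu t$ and $(1+\epsilon)\mu t$ respectively, which proves \eqref{crude}.

Let $t_*$ be large. Let $\Psi$ be the continuous function which equals $t^{1/10}$ on $[1,2t_*]$ and is proportional to $t^{2/3}$ afterwards. Choose $t_0$ at which $S/\Psi$ is at least half its supremum, and put
\begin{equation}\label{gauge}
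\sigma_0=S(t_0),\qquad w_0=\sqrt{t_0\sigma_0},\qquad
\sigma(t)=\sigma_0\max\{(t/t_0)^{1/10},(t/t_0)^{2/3}\},
\end{equation}
with $\sigma(t)=\sigma(1)$ for $t<1$. Then $S\le2\sigma$. So $\sigma$ is a gauge, with a logarithmic factor independent of $t_*$. \emph{We use this gauge in Sections~\ref{s-scale} and~\ref{s-lower} unless another is named.} The bounds on $S$ give
\[
ct_*^{1/90}\le\sigma_0\le Ct_0^{3/5},\qquad t_0\le Ct_*^{10}.
\]

The parameters are chosen in the following order. First, $K$ is a power of $\lceil\log n\rceil$ which is much larger than $L$, $J$ and each of the finitely many $O^*$ factors below. These factors depend on neither $K$ nor $t_*$. Various fixed powers of $K$ will then occur, with exponents independent of $t_*$. Last, $t_*$ is a power of $K$ so large that
\begin{equation}\label{large}
\sigma_0\text{ and }t_0/\sigma_0\text{ exceed all these powers of }K .
\end{equation}
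All lengths in this section are thus bounded by powers of $\log n$.

\begin{lem}\label{tail}
There is an absolute constant $a$ such that, for some $t\in[t_0K^{-a},t_0K^a]$,
\[
\Prob(T_t\ge\mu t+\sigma_0K^{-a})\ge K^{-a}.
\]
\end{lem}

\begin{proof}
For $r\ge2$ let $\mathcal F_r$ be the family of pairs $u,v$ with times in $[0,t_0K^r]$, positions in $[-w_0K^r,w_0K^r]$, and duration at least $t_0K^{-r}$. By \eqref{large} their slopes are $o(1)$. Apply Lemma~\ref{reg}(ii) with $h=t_0K^{-20r}$, for which $\sigma(h)=\sigma_0K^{-2r}$ and $w(h)=w_0K^{-11r}$. It gives a \emph{net} of at most $K^{100r}$ pairs such that w.o.p.\ every value of $Z$ on $\mathcal F_r$ is within $\sigma_0K^{-r}$ of the value at a nearby pair of the net.

Put $r_0=1200$, $r=101r_0$ and $a=102r$. Suppose that the lemma fails. Then
\begin{equation}\label{star}
\Prob\bigl(Z\le2\sigma_0K^{-r}\text{ on all of }\mathcal F_r\bigr)\ge1-K^{-r}.
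\end{equation}
We shall deduce that $S(t_0)<\sigma_0$, which is absurd. Put $t'=t_0K^{-20}$, so that $\sigma(t')=\sigma_0K^{-2}$.

\medskip
\emph{Step 1: the lower tail at length $t'$.} Cut an optimal chain from $(0,0)$ to $(t_0K^{r_0},0)$ into pieces of duration $t_0K^2$. W.o.p.\ the average of $Z$ over the pieces is at least $-O^*(\sigma_0K^{2-r_0/3}+1)$. Put $\varepsilon_0=\sigma_0K^{4-r_0/3}=\sigma_0K^{-396}$. Then w.o.p.\ some pair of about this duration in the net of $\mathcal F_{r_0}$ has $Z\ge-\varepsilon_0$. So there is a deterministic $t\in[t_0K^2/2,2t_0K^2]$ with
\[
\Prob\bigl(T((0,0),(t,0))\ge\mu t-\varepsilon_0\bigr)\ge\tfrac12K^{-100r_0}.
\]
With probability at least $\frac14K^{-100r_0}$, this event and the event in \eqref{star} both occur.

In that case let $z_i$ be the point of an optimal curve at time $it'$, for $0\le i\le K^{22}/4$. W.o.p.\ these points are within the range of $\mathcal F_r$. Bound the parts of the chain before and after $z_i$ by \eqref{star}. This shows that the position $y_i$ of $z_i$ satisfies $y_i^2\le Ct\varepsilon_0$, so that $|y_i|\le w_0K^{-196}$. Bounding instead the parts before $z_i$ and after $z_{i+1}$ gives $T(z_i,z_{i+1})\ge\mu t'-2\varepsilon_0$.

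By Lemma~\ref{reg}(ii) with $h=t_0K^{-300}$, all the corresponding passage times from $(it',0)$ to $((i+1)t',0)$ are at least $\mu t'-\sigma_0K^{-22}$. These are at least $K^{22}/5$ independent events of equal probability, and they occur together with probability at least $K^{-r}$. Hence
\begin{equation}\label{low}
\Prob(T_{t'}<\mu t'-\sigma_0K^{-22})\le K^{-21}.
\end{equation}

\medskip
\emph{Step 2: both tails at length $t_0$.} By \eqref{low} and $S(t')\le2\sigma_0K^{-2}$, we have $\E(\mu t'-T_{t'})_+\le2\sigma_0K^{-22}$. Superadditivity over $K^{20}$ squares and \eqref{HJ} now give $\|(\mu t_0-T_{t_0})_+\|_\psi=o(\sigma_0)$.

For the upper tail, divide $0\le s\le t_0$ into $K^{20}$ slabs of duration $t'$. Let $Y_i$ be the supremum of $Z_+$ over pairs on the two boundary lines of slab $i$, with positions in $[-t_0,t_0]$. Let $Y_i'$ be the same supremum with positions in $[-w_0K^r,w_0K^r]$. Then $\|Y_i\|_\psi=O^*(\sigma_0K^{-2})$. Together with \eqref{star}, this shows that the independent variables
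\[
X_i=Y_i'+(Y_i-\sigma_0)_+\le2Y_i
\]
have $\E X_i\le\sigma_0K^{-22}$.

Cut an optimal chain from $(0,0)$ to $(t_0,0)$ at the boundary lines. Either all cutting points have $|y|\le w_0K^r$, or the values of $d$ for the pieces add up to at most $t_0-\sigma_0K^{2r}/2$. In both cases
\[
T_{t_0}-\mu t_0\le\sum X_i+K^{20}b .
\]
By \eqref{HJ}, Lemma~\ref{blocks} and \eqref{large}, the right side has norm $o(\sigma_0)$. Thus $S(t_0)=o(\sigma_0)$, a contradiction.
\end{proof}

We can now state what will be needed later. Put $g=\sigma_0K^{-a}/25$.

\begin{lem}\label{edge}
For every constant $\beta\ge a$ there are $h\in[t_0K^{-a},t_0K^{14a}]$ and a number $\lambda$ such that
\[
\Prob(T_h>\lambda)\le K^{-\beta},\qquad \Prob(T_h\ge\lambda+5g)\ge K^{-2\beta}.
\]
\end{lem}

\begin{proof}
Let $q(t)$ be the largest $q$ with $\Prob(T_t\ge\mu t+q)\ge K^{-\beta}$. Then $q(t)\le K\sigma(t)$. For the $t$ of Lemma~\ref{tail} we have $q(t)\ge25g$. Let $j\ge0$ be the first integer with $q(2^{j+1}t)\le\frac95q(2^jt)$. Since $\frac95>2^{2/3}$, this $j$ exists, and
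\[
(9/5)^j\le K^{2a+1}2^{2j/3}.
\]
Hence $2^j\le K^{12a}$. Put $h=2^{j+1}t$ and $\lambda=\mu h+\frac95q(h/2)$. The first inequality holds because $q(h)\le\frac95q(h/2)$. For the second, two independent squares give $T_h\ge\mu h+2q(h/2)\ge\lambda+5g$ with probability at least $K^{-2\beta}$.
\end{proof}

\section{{\bf Opening a Corridor and the Lower Bound}}\label{s-lower}

Fix $0<\kappa<1/100$ and let $n$ be an integer. We use the construction of Section~\ref{s-cut} with $t=n$ and
\[
\tau=K\lceil t_0K^{15a}\rceil,\qquad D=Kw(\tau),\qquad m=KD .
\]
These are bounded by powers of $\log n$, and $m=o(\tau)$ by \eqref{large}. The macroscopic parameters are
\[
R=n^{2/3-2\kappa},\qquad\Theta=n^{1/3-3\kappa},\qquad \Theta^2/2\le x\le\Theta^2,\qquad|\theta|\le\Theta .
\]

Fix a target $z'=(n,y')$ with $|y'|\le R$. If $z'$ is not in the corridor, then $z'=z^\sharp$ for a unique $z$, and we put $\Delta=M'(z')-M(z)$. If $z'$ is in the corridor we put $\Delta=0$. Define the events
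\begin{align*}
\mathcal A&=\{\theta-2g\le T'(B',z')-T'(A,z')\le\theta-g\},\\
\mathcal B&=\{z'\text{ is in the corridor, or }\theta<\rho(z)\le\theta+J\},\\
\mathcal G&=\{\Delta\ge g\}.
\end{align*}
By Lemma~\ref{cut}, up to a negligible error,
\begin{equation}\label{balance}
\E\Delta\ge g\,\Prob(\mathcal G)-K^C\sigma_0\Prob(\mathcal B).
\end{equation}
Here and below, the exponents in $K^C$ do not depend on $t_*$. Our aim is to show that a narrow defeat of $B'$ can be turned into a gain.

\begin{lem}\label{gain}
Up to a negligible error, $\Prob(\mathcal G)\ge K^{-C}(\Prob(\mathcal A)-\Prob(\mathcal B))$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the intersection of $\mathcal A\setminus(\mathcal B\cup\mathcal G)$ with all the overwhelming events for $\omega$ and $\omega'$ used in this proof. It suffices to show that $\Prob(\mathcal G)\ge K^{-C}\Prob(\mathcal E)$.

On $\mathcal E$, case (ii) of Lemma~\ref{cut} is impossible, since it would give
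\[
T'(A,z')\ge T'(B',z')-\theta+g\ge M(z)+g .
\]
So case (i) holds. Thus $z'=z$ is to the left of the wall, and $M(z)\le T'(A,z)<M(z)+g$. Consequently
\begin{equation}\label{narrow}
M(z)-2g\le T'(B',z)-\theta<M(z).
\end{equation}
Let $\gamma$ be the curve of an optimal chain from $B'$ to $z$ in $\omega'$, chosen by a fixed rule. By Lemma~\ref{reg}(i), it moves by $O^*(w(\tau))\le D$ in any time interval of length $4\tau$.

\medskip
\emph{Step 1: the curve crosses the corridor slowly.} Put $r_k=\gamma(k)-W_k$. Then $r_0\ge m$, $r_n\le0$ and $r_{k+1}\ge r_k-CL$. Let $k_1$ be the last integer with $r_{k_1}\ge2m/3$, and let $k_2$ be the first later integer with $r_{k_2}<m/3$. We claim that $k_2-k_1\ge3\tau$.

Choose an $A$-point $p$ with $s_p\in[k_2-3L,k_2]$ and $y_p\ge W_{k_2}-6L$. Then $|y_p-\gamma(s_p)|\le m$. By Lemma~\ref{reg}(i) with the gauge $(1+t)^{1/2}$,
\[
y_p=x+O(m+s_pR/n)+O^*(s_p^{3/4}).
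\]
Suppose first that $s_p\le x\tau$. Then $y_p=(1+o(1))x$, and $s_p\ge y_p$ because $p\ge A$. Therefore
\[
\rho(p)\ge T(B,p)-T(A,p)\ge cx^2/s_p-O^*(\sqrt{s_p})\ge cx/\tau>\Theta ,
\]
which is impossible for an $A$-point. So $s_p>x\tau$, and the pair $A,p$ has slope at most $2/\tau$.

Now suppose that $k_2-k_1<3\tau$. Apply Lemma~\ref{reg}(i) and \eqref{left} to an optimal chain from $A$ to $p$ in $\omega$. This gives $W_{k_2}-W_{k_1}\le O^*(w(\tau))$. (If $k_1>s_p$, the bound is immediate from the definition of the wall.) Hence $r_{k_1}-r_{k_2}\le O^*(w(\tau))<m/3$, a contradiction. The claim follows.

A \emph{box} is a set $[i\tau,(i+1)\tau)\times[jD-m/4,jD+m/4]$ in the $(s,y)$-plane, where $i,j\in\Z$ and $0\le i\le n/\tau-1$. For an integer $1\le\nu\le3\log_2n$, let $\mathcal N_\nu$ be the number of boxes which are contained in the corridor and satisfy
\begin{equation}\label{level}
|\gamma(i\tau)-jD|\le10\nu D .
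\end{equation}
By the claim, $\mathcal N_1\ge1$. Also $\mathcal N_\nu\le n^2$. So $\mathcal N_{\nu+1}\le2\mathcal N_\nu$ for some $\nu\le2\log_2n+1$. We can therefore fix a deterministic $\nu$ and a power of two $Q$ such that the event
\[
\mathcal E'=\mathcal E\cap\{\mathcal N_\nu\ge Q,\ \mathcal N_{\nu+1}\le4Q\}
\]
has probability at least $\Prob(\mathcal E)/K$.

\medskip
\emph{Step 2: each of these boxes offers an improvement.} Take $h$ and $\lambda$ from Lemma~\ref{edge}, with $\beta$ to be chosen shortly, and put $h'=t_0K^{-20a}$. A \emph{cell} is a pair $e=(u,v)$ with
\[
u\in(\tau/K)\Z\times w(h')\Z,\qquad v=u+\bigl(\sqrt{h^2+\eta^2},\eta\bigr),\qquad \eta\in w(h')\Z,\quad|\eta|\le Kw(h).
\]
Thus $d(u,v)=h$, and by \eqref{large} the duration of a cell is at most $h+h'$. A cell belongs to a box if $u$ does. The number of cells in a box is at most $K^{C_1}$, where $C_1$ depends only on $a$. Fix $\beta=C_1+a$.

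Each box consists of $K$ layers of duration $\tau/K$. With probability at least $1/2$, all cells of the box in a given layer have $T'(u,v)\le\lambda$. Different layers are independent. So w.o.p.\ every box has such a layer, other than its first and its last.

Let $U_e$ be the part of the rectangle of $e$ within $Kw(h)$, in position, of the segment from $u$ to $v$. Call $e$ \emph{fast} if $U_e$ contains a chain of size at least $\lambda+5g$. By Lemmas~\ref{edge} and~\ref{reg}(i), this has probability at least $\frac12K^{-2\beta}$.

On $\mathcal E'$, in each box counted by $\mathcal N_\nu$, \emph{select} a cell $e=(u,v)$ in such a layer, with $y_u$ within $w(h')$ of $\gamma(s_u)$ and $y_v$ within $w(h')$ of $\gamma(s_u+h)$. The set $U_e$ lies within $(10\nu+3)D$ of the central line of the box, and hence in the corridor.

Put $p=\gamma[s_u-h']$ and $p'=\gamma[s_v+h']$. Both $T'(p,u)$ and $T'(v,p')$ equal $\mu h'+O^*(\sigma(h'))$. So Lemma~\ref{reg}(ii) gives
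\[
T'(p,p')\le T'(p,u)+\lambda+T'(v,p')+O^*(\sigma(h')).
\]
Since $\sigma(h')=\sigma_0K^{-2a}$, this error is $o(g)$.

Now replace the points in $U_e$ by any configuration for which $e$ is fast. Join the old chain before $p$, an optimal chain from $p$ to $u$, the fast chain, an optimal chain from $v$ to $p'$, and the old chain after $p'$. Only the fast chain meets $U_e$. We obtain a chain $\Gamma_e$ from $B'$ to $z$ which stays within $2D$ of $\gamma$. By \eqref{narrow},
\begin{equation}\label{better}
|\Gamma_e|\ge T'(B',z)+4g\ge\theta+M(z)+2g .
\end{equation}

\medskip
\emph{Step 3: counting.} Condition on $\omega$. This fixes the wall, $M(z)$, and $\omega'$ outside the corridor. Inside the corridor, $\omega'$ is still a Poisson process. Let $\mathcal E_e$ be the event that $\mathcal E'$ occurs and $e$ is selected. At most $K$ boxes with a given $i$ satisfy \eqref{level}, so
\[
\sum_e\Prob(\mathcal E_e\mid\omega)\ge QK^{-1}\Prob(\mathcal E'\mid\omega).
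\]
Let $\mathcal R_e$ be the event that $e$ is fast and that $\mathcal E_e$ has positive conditional probability given $\omega$ and the points of $\omega'$ outside $U_e$. By independence,
\[
\Prob(\mathcal R_e\mid\omega)\ge\tfrac12K^{-2\beta}\Prob(\mathcal E_e\mid\omega).
\]
By \eqref{better}, $\mathcal R_e\subset\mathcal G$.

It remains to bound the overlap of the events $\mathcal R_e$. Fix a configuration in $\mathcal R_e$. It agrees outside $U_e$ with some configuration in $\mathcal E_e$. Let $\gamma$ be the curve of the latter, and let $\Gamma_e$ be the chain constructed above.

Suppose that our configuration also lies in $\mathcal R_f$. It then agrees outside $U_f$ with a configuration which satisfies \eqref{narrow}. By \eqref{better}, $\Gamma_e$ must meet $U_f$. Now $f$ belongs to a box in the corridor, and $U_f$ is within $(10\nu+3)D$ of the central line of that box. So $\gamma$ satisfies \eqref{level} for that box with $\nu+1$ in place of $\nu$. There are at most $4Q$ such boxes, and hence at most $4QK^{C_1}$ such cells $f$. Therefore
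\[
4QK^{C_1}\Prob(\mathcal G)\ge\sum_e\Prob(\mathcal R_e)\ge\tfrac12QK^{-2\beta-2}\Prob(\mathcal E).\qedhere
\]
\end{proof}

Summing these gains gives the result of this section.

\begin{lem}\label{lower}
For large $n$ there are $0\le x\le\Theta^2$ and $|y|\le R$ such that
\[
\E\bigl|T((0,x),(n,y))-T((0,0),(n,y))\bigr|\ge n^{1/3-7\kappa/2}.
\]
\end{lem}

\begin{proof}
Let $\delta_x$ be the difference in the statement, with $y$ uniform on $[-R,R]$ and independent of $\omega$. Suppose that the lemma fails, so that $\E|\delta_x|\le\Theta n^{-\kappa/2}$ for all $x\le\Theta^2$. Put
\[
I(x)=\int_{-\Theta}^\Theta\E(\delta_x-\theta)_+\,d\theta .
\]
Then any two values of $I$ on $[0,\Theta^2]$ differ by at most $4\Theta^2n^{-\kappa/2}$.

Let $\Theta^2/2\le x\le\Theta^2-m$, and write $\langle\cdot\rangle$ for the average over $y'\in[-R,R]$. Since $\omega'$ is a Poisson process, $\E(\delta_{x+m}-\theta)_+-\E(\delta_x-\theta)_+$ is the expected difference between the averages of $M'-\mu n$ and of $M-\mu n$ over $[-R,R]$.

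By Lemma~\ref{upper}, both functions are w.o.p.\ $O(n^{1/3+\kappa/2})$ on $[-2R,2R]$. The map $z\mapsto z^\sharp$ preserves length, and it maps $[-R,R]$ onto itself apart from sets of length $O(m)$. Hence
\[
I(x+m)-I(x)=\int_{-\Theta}^\Theta\langle\E\Delta\rangle\,d\theta+O\bigl(\Theta mn^{1/3+\kappa/2}/R\bigr),
\]
and the error is $O(mn^{-\kappa/2})=o(1)$.

The law of $\omega'$ does not depend on $\theta$, so
\[
\int_{-\Theta}^\Theta\langle\Prob(\mathcal A)\rangle\,d\theta\ge g\,\Prob(|\delta_{x+m}|\le\Theta-2g)\ge g/2 .
\]
For $\mathcal B$, change variables from $z'$ to $z$ before integrating in $\theta$. Since $\rho$ does not depend on $\theta$,
\[
\int_{-\Theta}^\Theta\langle\Prob(\mathcal B)\rangle\,d\theta\le J(1+m/R)+\Theta m/R\le2J .
\]
By \eqref{balance} and Lemma~\ref{gain},
\[
I(x+m)-I(x)\ge K^{-C}g\,(g/2-2J)-2JK^C\sigma_0-o(1).
\]
The first term is quadratic in $\sigma_0$ and the second is linear. By \eqref{large}, the right side is at least $1$.

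Summing over at least $\Theta^2/(3m)$ steps gives $\Theta^2/(3m)\le4\Theta^2n^{-\kappa/2}$. This is false for large $n$, because $m$ is bounded by a power of $\log n$.
\end{proof}

\section{{\bf De-Poissonization}}\label{s-dep}

\begin{lem}\label{dep}
For any class, sum-closed or not, $l_N$ and $T_{\sqrt N}$ can be coupled so that $\E|l_N-T_{\sqrt N}|^p$ is bounded in $N$ for each $p$.
\end{lem}

\begin{proof}
By \cite{MT}, the class has at most $C^k$ members of length $k$. So $\Prob(l_N\ge k)\le(CN)^k/k!^2$, and $\|l_N\|_p\le C_p\sqrt N$.

Take independent uniform points in a square, and realize $l_j$ by the first $j$ of them. If $N'$ is an independent Poisson variable of mean $N$, then $l_{N'}$ has the law of $T_{\sqrt N}$. Put $N''=\max(N,N')$. The smaller sample is obtained from the larger by deleting $|N-N'|$ points at random. So $|l_N-l_{N'}|$ is at most the number of deleted points in an optimal subset of the larger sample.

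Given that sample, this number is hypergeometric with mean $\xi=l_{N''}|N-N'|/N''$. Its conditional $p$-th moment is at most $C_p(1+\xi)^p$. The moments of $\xi$ are bounded by constant multiples of those of $|N-N'|/\sqrt N$, which are bounded.
\end{proof}

\section{{\bf Proofs of the Main Theorems}}\label{s-pf}

\noindent{\bf Proof of Theorem~\ref{thm1}.}
By Lemma~\ref{dep} and \eqref{mean}, it suffices to prove the following as $n\to\infty$: an upper bound $n^{1/3+o(1)}$ for each $\|T_n-\mu n\|_p$, and, for integer $n$, lower bounds $n^{1/3-o(1)}$ for $\E|T_n-\E T_n|$ and for $\mu n-\E T_n$. The upper bound follows from Lemma~\ref{upper}.

For the lower bounds take $x,y$ from Lemma~\ref{lower}. Put $z=(n,y)$, $A=(0,0)$, $B=(0,x)$, $O=(-n,0)$ and $\delta=T(B,z)-T(A,z)$. The four pairs $(O,A)$, $(O,B)$, $(A,z)$, $(B,z)$ all have $n-Cn^{1/3-4\kappa}\le d\le n$. By monotonicity and \eqref{mean}, each of their passage times can be coupled with $T_n$ with an $L^1$ error $O(n^{1/3-4\kappa})$. Hence
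\[
n^{1/3-7\kappa/2}\le\E|\delta|\le2\,\E|T_n-\E T_n|+Cn^{1/3-4\kappa}.
\]

Next, go from $O$ to $z$ through whichever of $A$ and $B$ has the larger passage time to $z$. This choice is independent of the points at negative times. So
\[
2\mu n\ge\E T(O,z)\ge2\,\E T_n+\tfrac12\E|\delta|-Cn^{1/3-4\kappa}.
\]
Since $\kappa$ is arbitrarily small, both lower bounds follow.\hfill$\square$

\bigskip
\noindent{\bf Proof of Theorem~\ref{thm2}.}
Put $n=\sqrt N$ and fix a small $\kappa>0$. We show that w.o.p.\ every optimal curve from $(0,0)$ to $(n,0)$ satisfies
\begin{equation}\label{wander}
n^{2/3-\kappa}\le\max|\gamma|\le n^{2/3+\kappa}.
\end{equation}
Use a gauge $\sigma(t)=(1+t)^{1/3+\epsilon'}$ from Lemma~\ref{upper}, with $0<\epsilon'<\kappa/100$. The upper bound is then Lemma~\ref{reg}(i).

Suppose that $\max|\gamma|<n^{2/3-\kappa}$. Cut the chain into $j=\lceil n^\kappa\rceil$ pieces of duration $t=n/j$. Apply Lemma~\ref{reg}(ii) with $h=n^{1-3\kappa/2}$, for which $w(h)\ge n^{2/3-\kappa}$. It gives
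\[
T((0,0),(n,0))\le\sum_{i<j}T\bigl((it,0),((i+1)t,0)\bigr)+O^*(j\sigma(h)).
\]
The terms of the sum are independent. By the previous proof and \eqref{mean}, each has mean at most $\mu t-t^{1/3-\epsilon'}$. W.o.p.\ each is within $O^*(t^{1/3+\epsilon'})$ of its mean. By Hoeffding's inequality, w.o.p.\ the right side is at most
\[
\mu n-\tfrac12jt^{1/3-\epsilon'}\le\mu n-n^{1/3+\kappa/2}.
\]
This contradicts the fact that $\sigma$ is a gauge, and \eqref{wander} follows.

Finally, condition the square to contain exactly $N$ points. This event has probability at least $c/n$, so the overwhelming events remain overwhelming, and the pattern of the points is uniform on $S_N$. By (a), $\max|\gamma|$ differs by $O^*(1)$ from the largest value of $|y|$ on the chain. W.o.p.\ the two ranks of each point differ from $n$ times its original coordinates by $O^*(n)$. So
\[
\max_j|\pi(i_j)-i_j|=2n\max|\gamma|+O^*(n).
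\]
Since $n^{5/3}=N^{5/6}$, the theorem follows from \eqref{wander}.\hfill$\square$

\end{document}
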